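\documentclass[a4paper,leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\Co{\mathcal{C}}
\newcommand\D{\mathcal{D}}
\newcommand\W{\mathcal{W}}
\newcommand\F{\mathcal{F}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{An interval of eigenvalues for the singular $p$--Laplacian\\ on a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how large the Dirichlet spectrum of the $p$--Laplacian can be. For every $p\in(1,2)$ and every dimension $N\ge3$ we construct a bounded connected open set whose spectrum contains an interval, and a bounded open set on which every sufficiently large number is an eigenvalue. The domain consists of two tangent balls joined by infinitely many small disjoint pieces, each having two states of slightly different energy. The eigenfunctions are limits of constrained minimizers.
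\end{abstract}

\section{Introduction}

This paper concerns the size of the Dirichlet spectrum of the operator $\Delta_pu={\rm div}(|\nabla u|^{p-2}\nabla u)$. We begin with an informal account, leaving notation and tools to Section \ref{setting}.

Given a bounded open set $\Omega\subset\R^N$, the \emph{spectrum} $\sigma_p(\Omega)$ is the set of $\lambda\in\R$ for which
\begin{equation}\label{eq}
-\Delta_pu=\lambda|u|^{p-2}u,\qquad u\in W^{1,p}_0(\Omega),
\end{equation}
has a nontrivial weak solution. Equivalently, it is the set of critical values of $\int|\nabla u|^p$ on the unit sphere of $L^p(\Omega)$. It is closed, and it is discrete if $p=2$ or if $\Omega$ is an interval. What survives of discreteness in the other cases is an old problem (see \cite{Lq,FPS}). We consider its weakest form: \emph{must $\sigma_p(\Omega)$ have empty interior?} This is what one needs in order to reach a nonresonant problem by a small change of $\lambda$.

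Our construction resembles a device used by Serra and Tentarelli \cite{ST} for the NLS equation on graphs. They place many rescaled copies of one profile side by side in a small part of the domain. The supports are disjoint, so the energies add up and each copy has its own sign. We attach to a fixed domain infinitely many disjoint small pieces, called \emph{switches}, in each of which a solution can choose between two states. The energy differences add up, within constant factors. If they decrease slowly enough, their subsums fill an interval.

There are two difficulties. First, on a set of diameter $r$ problem \eqref{eq} is a perturbation of size $\lambda r^p$ of a strictly convex problem, so two states can coexist only under very accurate tuning. Second, the tuning must survive changes of $\lambda$ and of the states of all the other switches. There is not enough room to provide a separate switch for each case.

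The proof goes as follows. Inside a solid torus, a solution whose boundary values alternate rapidly in sign is very small. For $p<2$, adding a small constant to it there costs almost no energy, so a weak potential creates two local minima (Section \ref{states}). The alternation is protected by symmetry. To this end the solution is led to the torus through cones, near whose vertices it forgets everything but its amplitude (Sections \ref{cones} and \ref{switch}). The potential is then replaced by small holes, and the switches are assembled in Section \ref{proofs}.

This leads to the following theorem.

\begin{theorem}\label{main}
Let $1<p<2$ and $N\ge3$.
\begin{itemize}
\item[(i)] There are a bounded connected open set $\Omega\subset\R^N$ and numbers $0<\lambda_*<\lambda^*$ such that $[\lambda_*,\lambda^*]\subset\sigma_p(\Omega)$.
\item[(ii)] There is a bounded open set $\Omega'\subset\R^N$ such that $[\lambda_*,+\infty)\subset\sigma_p(\Omega')$.
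\end{itemize}
\end{theorem}

\begin{remark}
No weight or potential appears in the statement, and the embedding of $W^{1,p}_0$ into $L^p$ is compact. Thus Sard's property fails for the Rayleigh quotient, although the Palais--Smale condition holds at every level. In particular, any min--max sequence misses a set of eigenvalues of positive measure.
\end{remark}

\begin{remark}
Outside an arbitrarily small neighborhood of their point of contact, $\Omega$ coincides with the union of two tangent balls. It is not smooth. The set $\Omega'$ has infinitely many components.
\end{remark}

An unbounded sequence of eigenvalues is given by the Krasnosel'skii genus \cite{GP}, and on a connected set the first one is simple and isolated (see \cite{Lq}). Eigenvalues outside this sequence were found by Binding and Rynne \cite{BR} for periodic and Neumann problems with a potential. For \eqref{eq} itself they were found recently by Bobkov \cite{Bo}, on planar rectangles and for $p$ close to $2$. Brasco and Franzina \cite{BF} obtained nondiscrete spectra on disconnected sets for a different problem, in which the constraint is the $L^q$ norm with $q<p$. None of these results gives an interval of eigenvalues of \eqref{eq}. For comparison, the spectrum of a finite graph is finite \cite{Co}, while on unbounded sets there may be essential spectrum \cite{BBF}.

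Several ideas are borrowed. Adding independent contributions with two critical values each is the scheme of Kupka's counterexample to Sard's theorem \cite{Ku}. Nonuniqueness below the first eigenvalue for $p<2$ was observed in \cite{FHTT}. Rapidly oscillating, exponentially decaying $p$--harmonic functions were used by Wolff \cite{Wo}. The replacement of a potential by holes goes back to \cite{CM}.

\section{Functional setting}\label{setting}

Throughout, $1<p<2$ and $N\ge3$. The letters $c,C$ denote positive constants depending only on $N$ and $p$, and $A\asymp B$ means $cB\le A\le CB$. We write $B_R=B(0,R)$, and $\lambda_B$ is the first eigenvalue of $B_1$. Let
\[
\tau(x_1,x_2,x_3,x'')=(x_1,-x_2,-x_3,x''),\qquad x''\in\R^{N-3}.
\]
A function is \emph{odd} if $u\circ\tau=-u$ and \emph{even} if $u\circ\tau=u$. For a $\tau$--invariant open set $O$, we denote by $X(O)$ the space of odd functions in $W^{1,p}_0(O)$. If the coefficients are even, an odd function that satisfies one of our equations against odd test functions satisfies it against all test functions.

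For vectors or scalars $\xi,\zeta$ we set
\[
\D(\xi,\zeta)=|\xi+\zeta|^p-|\xi|^p-p|\xi|^{p-2}\xi\cdot\zeta\asymp(|\xi|+|\zeta|)^{p-2}|\zeta|^2 .
\]
This equivalence and H\"older's inequality give
\begin{gather}
\D(\xi,t\xi+\zeta)\le Ct^2|\xi|^p+C|\zeta|^p\qquad(t\in\R),\label{Dup}\\
\|\zeta\|_p^2\le C\bigl(\|\xi\|_p+\|\zeta\|_p\bigr)^{2-p}\int\D(\xi,\zeta).\label{Dlow}
\end{gather}

We use the following standard facts \cite{Tr,MZ,Li}. In them $0\le\Lambda\le C$ and $R\le1$.
\begin{itemize}
\item[(E1)] Let $u\ge0$ and $-\Delta_pu\le\Lambda u^{p-1}$ in $B_{3R}$. Then Caccioppoli's inequality holds, and $\sup_{B_{2R}}u\le C_q(R^{-N}\int_{B_{3R}}u^q)^{1/q}$ for all $q>0$. Suppose also that $\Lambda R^p$ is small and that $u$ vanishes on a fixed fraction of $B_{2R}$, or on an $(N-1)$--dimensional disc of radius $R$ in $B_{2R}$. Then $\sup_{B_{2R}}u\le(1-c)\sup_{B_{3R}}u$. This applies to the positive and negative parts of a solution, extended by zero across the Dirichlet boundary.
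\item[(E2)] Positive solutions of $|\Delta_pu|\le\Lambda u^{p-1}$ satisfy the Harnack inequality. Nonnegative solutions of $\Delta_pu\le\Lambda u^{p-1}$ satisfy the weak Harnack inequality, also in its boundary form. Thus a lower bound propagates along a Harnack chain, losing a fixed factor for each ball.
\item[(E3)] Bounded functions with bounded $\Delta_pu$ satisfy $C^{1,\alpha_0}$ estimates in the interior, and up to smooth parts of the boundary on which they vanish.
\item[(E4)] If $W\ge0$ is bounded, the comparison principle holds for $\Delta_pu=W|u|^{p-2}u$. If $u$ is a solution and $s,t\ge0$, then $tu+s$ is a supersolution and $tu-s$ is a subsolution.
\end{itemize}

\begin{lemma}\label{power}
Let $W_0,W$ be bounded, with $0\le W_0\le W\le q^{p-1}W_0$ for some $q>1$. Let $0<u_0\le1$ solve $\Delta_pu_0=W_0u_0^{p-1}$ in a bounded open set, and let $u$ be the solution with potential $W$ and the same boundary values. Then $u_0^q\le u\le u_0$.
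\end{lemma}

\begin{proof}
The function $u_0$ is a supersolution for $W$. Since $\Delta_p(u_0^q)\ge q^{p-1}u_0^{(q-1)(p-1)}\Delta_pu_0\ge W(u_0^q)^{p-1}$, the function $u_0^q$ is a subsolution.
\end{proof}

For a unit vector $e$ we define
\[
\Co(e)=\{x: x\cdot e>|x|\cos(\pi/8)\},\qquad \Co_R(e)=\Co(e)\cap B_R,\qquad\Sigma_R(e)=\Co(e)\cap\partial B_R .
\]
The \emph{lateral boundary} of $\Co_R(e)$ is $\partial\Co(e)\cap B_R$. We need two deeper results. The first is a special case of the theorem of Lewis and Nystr\"om for Lipschitz domains.

\begin{theorem}[\cite{LN}]\label{bhi}
Let $u,v$ be positive and $p$--harmonic in $\Co_1(e)$, vanishing continuously on the lateral boundary. Then, for $s\le c$, the oscillation of $\log(u/v)$ on $\Co_s(e)$ is at most $Cs^{c}$.
\end{theorem}

The second is the homogenization theorem for periodically perforated media, valid for $1<p<N$, applied in finitely many cubes. By a \emph{perforation} of $O$ we mean a finite union of disjoint closed balls contained in $O$.

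\begin{theorem}[\cite{AB}]\label{holes}
Let $O$ be bounded and open. Let $V\ge0$ be constant on each of finitely many disjoint closed cubes in $O$, and zero elsewhere. There are perforations $K_i$, contained in these cubes, with the following properties.
\begin{itemize}
\item[(i)] If $u_i\rightharpoonup u$ in $W^{1,p}(O)$ and $u_i=0$ on $K_i$, then $\liminf\int_O|\nabla u_i|^p\ge\int_O(|\nabla u|^p+V|u|^p)$.
\item[(ii)] For every $u\in W^{1,p}(O)$ there is such a sequence with $u_i-u\in W^{1,p}_0(O)$ and $\int_O|\nabla u_i|^p\to\int_O(|\nabla u|^p+V|u|^p)$.
\end{itemize}
\end{theorem}

The construction is local. Hence, if $V$ is even and the cubes are exchanged in pairs by $\tau$, we can take $K_i$ invariant under $\tau$, and $u_i$ odd when $u$ is odd.

\section{Some properties of solutions in cones}\label{cones}

Let $H=H_e$ be the $p$--harmonic function in $\Co_1(e)$ with boundary values $\dist(x,\partial\Co(e))$. It satisfies $0<H\le1$ and is invariant under the orthogonal maps that fix $e$. The next lemma says that, near the vertex, an almost positive solution is almost a multiple of $H$.

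\begin{lemma}\label{filter}
There are $\alpha,\rho_0\in(0,\frac12)$ and $L\ge1$, depending only on $N,p$, with the following property. Let $\rho\le\rho_0$ and $0<\varepsilon\le\rho^L$. Let $u\in W^{1,p}(\Co_1(e))$ satisfy
\[
|\Delta_pu|\le|u|^{p-1},\qquad u\ge-\varepsilon,\qquad u(e/2)=1 .
\]
Assume that the lateral trace of $u$ is at most $\varepsilon$ and vanishes outside $B_\varepsilon$. Then $\rho^C\le u(\rho e)\le\rho^{-C}$ and
\[
\Bigl|\frac{u(x)}{u(\rho e)}\,\frac{H(\rho e)}{H(x)}-1\Bigr|\le\rho^\alpha\qquad\text{for }x\in\Sigma_\rho(e).
\]
\end{lemma}

\begin{proof}
The function $v=u+2\varepsilon$ is positive and satisfies $|\Delta_pv|\le v^{p-1}$. By (E2), for $R\le1/8$,
\[
R^C\le v(Re)\le R^{-C},\qquad v(x)\le C\bigl(R/\dist(x,\partial\Co)\bigr)^Cv(Re)\quad\text{in }\Co_{3R}.
\]
This gives the bounds on $u(\rho e)$ if $L$ is large. We apply (E1), with $q$ small, to $\max\{u,\varepsilon\}$ extended by $\varepsilon$, and obtain $|u|\le Cv(Re)$ in $\Co_{2R}$.

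Let $s=\rho^\kappa$ and $R=\rho/s$, with $\kappa\in(0,\frac12)$ to be chosen. Set $\tilde u=u(R\,\cdot)/u(Re)$ and $\tilde\varepsilon=\varepsilon/u(Re)$. For $L$ large we have $\tilde\varepsilon\le R$. Moreover $|\tilde u|\le C$ and $|\Delta_p\tilde u|\le CR^p$ in $\Co_2$, and $\tilde u\ge c$ near $e/2$.

Let $h$ be $p$--harmonic in $\Co_1$ with boundary values $(\tilde u-\tilde\varepsilon)^+$. Then $0\le h\le C$, and $\|\nabla h\|_p\le C$ by Caccioppoli's inequality for $(\tilde u-\tilde\varepsilon)^+$. We test the difference of the two equations with
\[
\psi={\rm sign}(\tilde u-h)\,(|\tilde u-h|-\tilde\varepsilon)^+\in W^{1,p}_0(\Co_1)
\]
and find $\int\D(\nabla h,\nabla\psi)\le CR^p$. By \eqref{Dlow} and Poincar\'e's inequality, $\|\tilde u-h\|_p\le CR^{1/2}$. In particular $h(e/2)\ge c$.

On $\Co\cap\{s/2<|x|<2s\}$ both functions vanish laterally and, by (E3), have $C^{1,\alpha_0}$ norm at most $Cs^{-C}$. By interpolation $|\nabla(\tilde u-h)|\le Cs^{-C}R^c$ there. The Harnack inequality and the Hopf barrier give $h\ge cs^C\dist(x,\partial\Co)$ on $\Sigma_s$. Hence $|\tilde u/h-1|\le Cs^{-C}R^c$ on $\Sigma_s$. By Theorem \ref{bhi}, the oscillation of $\log(h/H(R\,\cdot))$ on $\Sigma_s$ is at most $Cs^c$. For $\kappa$ small, both errors are bounded by a positive power of $\rho$.
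\end{proof}

\section{Construction of a switch}\label{switch}

In Sections \ref{switch} and \ref{states}, $k$ is a large integer and
\[
r=k^{-16},\qquad m=\lceil(\log k)^2\rceil,\qquad\delta=e^{-m},\qquad\eta=2^{-k},\qquad\omega_k=r^pm^{-2N}\eta^p .
\]
For every fixed $C$, the quantities $m^C/k$, $k^C\delta$ and $e^{Cm^2}\eta$ tend to zero. The symbol $o(1)$ refers to $k\to\infty$ and is uniform in all other data. The switch is built at unit scale and will later be shrunk by the factor $r$. It is designed for the values
\begin{equation}\label{window}
\lambda\in[\lambda_0-k^{-4},\lambda_0],\qquad\text{where }\lambda_0\in[\lambda_B/2,2\lambda_B]\text{ is given}.
\end{equation}
We set $w_0=k^{-2}r^p$ and $w=w_0+(\lambda_0-\lambda)r^p$, so that
\begin{equation}\label{w}
w_0\le w\le(1+k^{-2})w_0 .
\end{equation}

We first describe the shape of the switch. Let $\theta$ be the polar angle of $(x_1,x_2)$. The half--hyperplanes $\theta=j\pi/m$, called \emph{walls}, divide $\R^N$ into the sectors
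\[
\Theta_j=\{(j-1)\pi/m<\theta<j\pi/m\},\qquad j=1,\dots,2m.
\]
Let $s_j=(-1)^{j-1}$, and let $\nu_j$ be the unit vector in the $(x_1,x_2)$--plane that bisects $\Theta_j$. For small numbers $a,h$, fixed below, set $n_j=a\nu_j$ and $b=a/(10m)$; we shall have $h\ll b$. Let $G$ be the union of the following open sets:
\begin{itemize}
\item the two \emph{trunks} $\Co_1(\pm e_3)$;
\item the \emph{tubes}, namely the $b/10$--neighborhoods of the segments joining $n_j-b\nu_j$ to $n_j-b\nu_j+5as_je_3$;
\item the \emph{funnels} $n_j+\Co_b(-\nu_j)$ and the \emph{necks} $B(n_j,h)$;
\item the \emph{spokes} $(n_j+\Co_1(\nu_j))\cap\Theta_j$;
\item the set $T=\{d<0\}$, made of two solid tori, where
\[
d(x)=m\bigl(\dist(x,\Gamma\cup\tau\Gamma)-\tfrac1{50}\bigr),\qquad\Gamma=\{x_1^2+x_2^2=\tfrac14,\ x_3=\tfrac1{10},\ x''=0\}.
\]
\end{itemize}
Thus the trunk $\Co_1(s_je_3)$ is joined to $T$ through the $j$th tube, funnel, neck and spoke, in this order, and these four pieces lie in $\Theta_j$. Tubes, funnels and necks lie in $B_{6a}$. The spokes cover $\{d<m/50\}$ except for the walls, and different spokes communicate across the walls only inside $T$. The set $G\subset B_2$ is connected and $\tau$--invariant.

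The complement of $G$ fills a fixed fraction of $B_R$ for $12a\le R\le1/4$, and of $B(n_j,R)$ for $2h\le R\le b/2$. Iterating (E1), we find $\gamma\in(0,1)$, depending only on $N,p$, such that
\begin{equation}\label{leak}
\sup_{B_{7a}}u\le Ca^\gamma\|u\|_{L^p(B_{1/4})},\qquad\sup_{B(n_j,2h)}u\le C(h/b)^\gamma\|u\|_{L^p(B_{1/4})}
\end{equation}
whenever $u\ge0$ vanishes outside $G$ and $-\Delta_pu\le Cr^pu^{p-1}$ in $B_{1/4}$. With the constants of Lemma \ref{filter}, we now fix
\[
\rho=\delta^{1/\alpha},\qquad a=\rho^{4L/\gamma},\qquad h=\delta^{L'},
\]
where $L'=L'(N,p)$ is a large constant chosen in Lemma \ref{ports}.

The \emph{ports} are the sets $\Pi_j=n_j+\Sigma_{\rho b/2}(-\nu_j)$, with centers $y_j=n_j-\frac{\rho b}2\nu_j$. On $\Pi_j$, let $H_j$ be the multiple of $H_{-\nu_j}(2(x-n_j)/b)$ with $H_j(y_j)=1$; note that $H_j\le e^{Cm}$. The \emph{wheel} $\W$ is the part of $G$ beyond the ports: the union of $T$, the spokes, the necks and the cones $n_j+\Co_{\rho b/2}(-\nu_j)$. Unlike $G$, it is invariant under the reflections in the walls and under $x_3\mapsto-x_3$.

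Let $\F$ be the union of $\Co_{\rho_0}(e_3)$ and of the tubes and funnels with $s_j=1$. Let $Z_w$ solve $\Delta_pZ=wZ^{p-1}$ in $\F$, with $Z=H_{e_3}$ on $\Sigma_{\rho_0}(e_3)$ and $Z=0$ on the rest of $\partial\F$. We set
\[
g=Z_{w_0}(y_1).
\]
For $s_j=1$, the points $y_j$ and $n_j-\frac b4\nu_j$ are joined to the center of $\Sigma_{\rho_0}(e_3)$ by Harnack chains of at most $Cm$ balls. So, by (E2), Lemma \ref{power} and \eqref{w}, at these points
\begin{equation}\label{Z}
e^{-Cm}\le\tfrac12Z_{w_0}\le Z_w\le Z_{w_0},
\end{equation}
with $C$ independent of $L'$.

Next we construct a potential which gives the solution a prescribed size $\vartheta$ all around $T$. We take $\vartheta=k^M\eta$, where $M=M(N,p)$ is fixed in Proposition \ref{expansion}.

\begin{lemma}\label{equal}
There are a bounded function $V_1\ge0$, supported in $\{5\le d\le7\}$ and invariant under the above reflections, and a point $x^+$ in the torus around $\Gamma$ with $\theta(x^+)=\pi/2m$ and $d(x^+)<-20$, having the following property. For every $w$ as in \eqref{w}, let $U$ solve
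\begin{equation}\label{wheeleq}
\Delta_pU=(w+V_1)|U|^{p-2}U\quad\text{in }\W,
\end{equation}
with $U=s_jgH_j$ on $\Pi_j$ and $U=0$ on the rest of $\partial\W$. Then $U$ changes sign under the reflections in the walls, $s_jU>0$ in $\W\cap\Theta_j$, and
\begin{itemize}
\item[(i)] $|U|\le2\vartheta$ in $\{d<6\}$,
\item[(ii)] $|U(x)|\ge c\vartheta\,(m\dist(x,{\rm walls}))^C$ in $\{-2<d<-1\}$,
\item[(iii)] $U(x^+)=(1+o(1))\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\kappa>0$ let $U_0$ minimize, with the stated boundary values, the strictly convex functional
\[
\int_\W\bigl(|\nabla u|^p+w_0|u|^p\bigr)+\kappa\int_{\{5<d<7\}}\bigl((|u|-\vartheta)^+\bigr)^2 .
\]
By uniqueness, $U_0$ has the symmetries of its data. Hence it vanishes on the walls, and $0<s_jU_0\le e^{Cm}$ in $\W\cap\Theta_j$. It solves \eqref{wheeleq} with $w=w_0$ and with $V_1=\frac{2\kappa}p(|U_0|-\vartheta)^+|U_0|^{1-p}$ on $\{5<d<7\}$.

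As $\kappa\to\infty$, the $p$--subharmonic function $(|U_0|-\vartheta)^+$ tends to zero in $L^2(\{5<d<7\})$, hence uniformly on $\{d=6\}$ by (E1). We fix $\kappa$ so that $|U_0|\le2\vartheta$ there. The maximum principle then gives (i) for $U_0$.

A point of the bisecting hyperplane of $\Theta_j$ with $d=8$ is joined to $y_j$ by a Harnack chain of at most $Cm^2$ balls in $\W\cap\Theta_j\cap\{d>7\}$. Therefore $s_jU_0\ge e^{-Cm^2}>\vartheta$ within distance $c/m$ of such a point. Since $V_1=0$ where $|U_0|\le\vartheta$, the function $v=\min\{s_jU_0,\vartheta\}$ satisfies $\Delta_pv\le w_0v^{p-1}$ in $\W\cap\Theta_j$. By (E2), $v\ge c\vartheta$ on the bisecting hyperplane for $-20\le d\le8$. Continuing the chains towards the walls gives (ii) for $U_0$.

Every point of $\{d<5\}$ is within distance $1/m$ of a wall. Iterating (E1) with $R=1/m$, we get $|U_0|\le C\vartheta e^{-cm}<\eta$ on $\Gamma$. By continuity there is a point $x^+$ as required with $U_0(x^+)=\eta$.

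Finally, $U$ has the same symmetries by uniqueness. We apply Lemma \ref{power} in each sector to $e^{-Cm}|U_0|$, with $q=1+O(k^{-2})$. Since $(e^{-Cm}\eta)^{q-1}\to1$, properties (i)--(iii) follow for $U$.
\end{proof}

Let $x^-$ be the mirror image of $x^+$ in the wall $\theta=0$, and let $x^0$ be their midpoint. Let $Q^+,Q^-,Q^0$ be the balls of radius $m^{-2}$ about these points. For a small $\varepsilon_0=\varepsilon_0(p)>0$, the function
\[
f(t)=|t+1|^p+(1+\varepsilon_0)|t-1|^p-|t|^p
\]
satisfies
\begin{equation}\label{f}
f(t)\ge c|t|^p-C,\qquad\min_{\R}f<\min_{(-\infty,0]}f<f(0).
\end{equation}
Indeed, the last inequality holds for $\varepsilon_0=0$ because $p<2$, and it persists for small $\varepsilon_0$. The preceding one follows from $f(t)<f(-t)$ for $t>0$. Let $V_2$ be the even function which on $\{x_3>0\}$ equals
\[
\tfrac12\lambda_Br^p\bigl(\chi_{Q^+}+(1+\varepsilon_0)\chi_{Q^-}-\chi_{Q^0}\bigr).
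\]
We call $\Co_1(\pm e_3)\setminus B_{1/2}$ the \emph{collars}, and we define
\[
V=0\ \text{ on the collars},\qquad V=\lambda_0r^p+w_0+V_1+V_2\ \text{ on the rest of }G .
\]
The potential $V$ is bounded, even, nonnegative and independent of $\lambda$.

\section{The two states of a switch}\label{states}

For $\lambda$ as in \eqref{window} we consider
\[
J(u)=\int_G\bigl(|\nabla u|^p+(V-\lambda r^p)|u|^p\bigr),\qquad\ell(u)=\frac1{|Q^0|}\int_{Q^0}u .
\]
The sign of $\ell$ distinguishes the two states. The constant $C_*=C_*(N,p)$ below comes from Lemma \ref{apriori}, whose proof does not use the results of this section.

\begin{definition}
An \emph{admissible datum} is an odd function $\varphi$ on $G$ that vanishes outside $\Co_1(\pm e_3)\setminus B_{3/4}$ and on the lateral boundary of the trunks, and satisfies on $\Co_1(e_3)$
\[
\|\varphi\|_{C^{1,\alpha_0}}\le C_*,\qquad\varphi\ge-a^{\gamma/2},\qquad\varphi(e_3)=1 .
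\]
\end{definition}

The admissible data form a compact subset of $W^{1,p}(G)$. We first show that, at the ports, they all produce almost the same alternating values.

\begin{lemma}\label{ports}
Let $\varphi$ be admissible. Let $u\in\varphi+X(G)$ satisfy $\|u\|_{W^{1,p}}\le C$ and solve the Euler--Lagrange equation of $J$ in $G\setminus\overline T$. Then there is $A\asymp g$ such that
\begin{equation}\label{port}
(1-C\delta)AH_j\le s_ju\le(1+C\delta)AH_j\quad\text{on }\Pi_j,\qquad j=1,\dots,2m.
\end{equation}
\end{lemma}

\begin{proof}
The function $u$ is bounded by $C$ in the trunks. By \eqref{leak}, $|u|\le Ca^\gamma$ in $B_{7a}$, and $|u|\le\varepsilon:=C(h/b)^\gamma$ near the necks. So the trace of $u$ on $\partial\Co_1(e_3)$ is at least $-a^{\gamma/2}$. Comparison with a radial function of constant $p$--Laplacian gives, in this trunk,
\begin{equation}\label{neg}
\sup u^-\le a^{\gamma/2}+Cr^{p/(p-1)}\sup u^- .
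\end{equation}
Thus $u\ge-2a^{\gamma/2}=-2\rho^{2L}$ there, and $u(e_3/2)\asymp1$ by (E2).

We now use Lemma \ref{filter} three times. In the trunk, at radius $\rho_0$, it gives $u\asymp H$ on $\Sigma_{\rho_0}(e_3)$. By (E4),
\begin{equation}\label{uZ}
cZ_w-\varepsilon\le u\le CZ_w+\varepsilon\quad\text{in }\F .
\end{equation}
For $L'$ large, \eqref{Z} shows that $\varepsilon\le\delta g$, and so $A:=u(y_1)\asymp g$.

In the trunk, at radius $\rho$, it gives $u\circ P\le(1+3\delta)u$ on $\Sigma_\rho(e_3)$, where $P$ is any rotation of $(x_1,x_2)$ by a multiple of $2\pi/m$. The set $\F\cap B_\rho$ is invariant under $P$, so $u\circ P\le(1+3\delta)u+3\varepsilon$ in it, by (E4). Hence $u(y_j)=(1+O(\delta))A$ whenever $s_j=1$.

Finally, for $L'$ large, \eqref{Z} and \eqref{uZ} show that the lemma applies, after rescaling, in $n_j+\Co_{b/2}(-\nu_j)$ when $s_j=1$. It gives $u=(1+O(\delta))u(y_j)H_j$ on $\Pi_j$. The remaining ports are covered by oddness.
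\end{proof}

The error allowed in \eqref{port} is far larger than $\vartheta$, so the maximum principle alone says nothing useful in $T$. We have to show that the error remains small in \emph{relative} terms.

\begin{lemma}\label{stab}
Let $z$ solve \eqref{wheeleq}, satisfy \eqref{port} with $A=g$, and vanish on the rest of $\partial\W$. Then $|z-U|\le e^{-cm}\vartheta=o(\eta)$ in $\{d<-1/2\}$.
\end{lemma}

\begin{proof}
Let $\beta=(1-C\delta)/(1+C\delta)$. Let $Y$ solve \eqref{wheeleq} with the data of $U$, except that the negative ones are multiplied by $\beta$. Then $U\le Y$ and $z\le(1+C\delta)Y$. If $P$ is the reflection in a wall, $-z\circ P$ satisfies the same assumptions as $z$, while $-U\circ P=U$. So it suffices to prove the estimate for $Y$.

We first bound $Y$. Let $S=\sup_{\{d=2\}}Y^+$. Then $Y\le S$ in $\{d<2\}$. In $\{d>2\}$ the sectors are separated, and (E4) gives $Y\le U^++S$ in each of them. Thus $Y^+\le2\vartheta+S$ in $\{d<5\}$. As $Y^+$ vanishes on the walls outside $T$, (E1) yields $S\le(1-c)(2\vartheta+S)$. Hence $|Y|\le C\vartheta$ in $\{d<5\}$.

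Write $E(u)=\int_\W(|\nabla u|^p+(w+V_1)|u|^p)$ as $E_0+E_++E_-$. Here $E_0$ is the contribution of $\{d<3\}$, and $E_\pm$ is that of the rest of the sectors with $s_j=\pm1$. By Caccioppoli's inequality, $E_0(U)+E_0(Y)\le\mathcal E:=Cm^p\vartheta^p$. Compare $U$ with the function obtained by replacing it by $Y$ in the positive sectors for $d>3$, with linear interpolation for $2<d<3$. This gives
\begin{equation}\label{plus}
E_+(U)\le E_+(Y)+C\mathcal E .
\end{equation}

Let $\psi=1$ in $\{d<2\}$ and in the positive sectors. In the negative sectors let $\psi=\beta$ for $d>3$, and let $\psi$ be affine in $d$ for $2\le d\le3$. Then $\psi U$ has the boundary values of $Y$, and $Y/\psi$ has those of $U$. Set $\mathcal B=\int_{\{d<2\}}\D(\nabla U,\nabla Y-\nabla U)$. By minimality and convexity, $E(Y)\le E(\psi U)$ and $E(U)+\mathcal B\le E(Y/\psi)$, so that
\begin{align*}
(E_0+E_+)(Y)+E_-(Y)&\le(E_0+E_+)(U)+\beta^pE_-(U)+C\delta\mathcal E,\\
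(E_0+E_+)(U)+E_-(U)+\mathcal B&\le(E_0+E_+)(Y)+\beta^{-p}E_-(Y)+C\delta\mathcal E .
\end{align*}
We multiply the second inequality by $\beta^p$ and add the first. The terms $E_-$ cancel, and by \eqref{plus}
\[
\beta^p\mathcal B\le(1-\beta^p)\bigl((E_0+E_+)(U)-(E_0+E_+)(Y)\bigr)+C\delta\mathcal E\le C\delta\mathcal E .
\]
Now $Y-U$ vanishes on the walls in $\{0<d<2\}$. By \eqref{Dlow} and Poincar\'e's inequality, $\|Y-U\|_{L^p(\{d<2\})}\le m^C\delta^{1/2}\vartheta$. Interpolation with the interior estimate (E3) in $T$ concludes the proof.
\end{proof}

\begin{proposition}\label{expansion}
Let $u$ and $A$ be as in Lemma \ref{ports}. There is a number $J_u$ such that, for $I=\R$ and $I=(-\infty,0]$,
\[
\inf\{J(\tilde u):\tilde u\in u+X(\W),\ \ell(\tilde u)\in I\}=J_u+\lambda_B|B_1|(A/g)^p\,\omega_k\bigl(\min_If+o(1)\bigr).
\]
For $I=\{0\}$ the same holds with $\ge$ in place of $=$.
\end{proposition}

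\begin{proof}
By homogeneity we may assume $A=g$. Let $z$ solve \eqref{wheeleq} with the boundary values of $u$, and set $z=u$ outside $\W$. It is odd, by uniqueness. With $J_u=J(z)-\int V_2|z|^p$ we have, for all $v\in X(\W)$,
\begin{equation}\label{split}
J(z+v)=J_u+\mathcal B(v)+\int V_2|z+v|^p,
\end{equation}
where $\mathcal B(v)=\int_\W\bigl(\D(\nabla z,\nabla v)+(w+V_1)\D(z,v)\bigr)\ge0$.

By Lemma \ref{equal}(iii), (E2) and symmetry, $|U|\le C\eta(m\dist(x,{\rm walls}))^{-C}$ in $B(x^0,9/m)$. Then (E1) with small $q$ gives $|U|\le C\eta$ in $B(x^0,6/m)$. Let $B^*=B(x^0,2/m)$, which contains the three balls $Q^\pm,Q^0$. From Lemma \ref{stab}, (E1) and (E3) we get
\begin{equation}\label{cell}
\|\nabla z\|_{L^p(B^*)}\le C\eta,\qquad z=(\pm1+o(1))\eta\ \text{ in }Q^\pm,\qquad z=o(\eta)\ \text{ in }Q^0 .
\end{equation}

\emph{Upper bound.} Let $t$ minimize $f$ on $I$; by \eqref{f}, $t\ne0$. Set $\sigma=\vartheta(\eta/\vartheta)^{(2-p)/4}$, so that $\eta\ll\sigma\ll\vartheta$. Let $\zeta:\R\to[0,1]$ be Lipschitz, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Let $\chi=\min\{1,(-d-1)^+\}$. We define
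\[
v=t\eta\,\chi\,\zeta(z/\sigma)
\]
in the torus around $\Gamma$, and extend it to an odd function supported in $T$. By \eqref{Dup},
\[
\mathcal B(v)\le C\frac{\eta^2}{\sigma^2}\int_{\{d<-1\}}|\nabla z|^p+Cm^p\eta^p\,\bigl|\{-2<d<-1,\ |z|<2\sigma\}\bigr|+Cw\eta^p .
\]
The integral is at most $Cm^p\vartheta^p$, so the first term is at most $Cm^p\eta^p(\eta/\vartheta)^{(2-p)/2}$. The measure is at most $C(\sigma/\vartheta)^c$, by Lemmas \ref{equal}(ii) and \ref{stab}. Therefore
\[
\mathcal B(v)\le C\bigl(m^pk^{-cM}+k^{-2}r^p\bigr)\eta^p,
\]
with $c$ independent of $M$. We fix $M$ so large that this is $o(\omega_k)$. Since $v=t\eta$ on the three balls, \eqref{cell} shows that $\ell(z+v)\in I$ and that the last term of \eqref{split} is $\lambda_B|B_1|\omega_k(f(t)+o(1))$.

\emph{Lower bound.} It suffices to consider $v\in X(\W)$ with $J(z+v)\le J_u+C\omega_k$. Let $t\eta$ be the mean of $v$ on $B^*$. Let $y\eta$ be the largest of the numbers $(|Q|^{-1}\int_Q|v-t\eta|^p)^{1/p}$, for $Q=Q^+,Q^-,Q^0$. By Poincar\'e's inequality, $y\eta\le m^C\|\nabla v\|_{L^p(B^*)}$. So \eqref{Dlow} and \eqref{cell} give
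\[
\mathcal B(v)\ge m^{-C}\eta^p\min\{y^2,y^p\}\ge k\,\omega_k\min\{y^2,y^p\}.
\]
Moreover, by \eqref{cell},
\[
\int V_2|z+v|^p\ge\lambda_B|B_1|\,\omega_k\Bigl(f(t)-C(y+o(1))(1+|t|+y)^{p-1}\Bigr).
\]
By \eqref{f} and Young's inequality, these two bounds force $|t|\le C$ and $y=o(1)$. Then $\ell(z+v)=(t+o(1))\eta$ and $J(z+v)\ge J_u+\lambda_B|B_1|\omega_k(f(t)+o(1))$, as required.
\end{proof}

We can now remove the potential. For a $\tau$--invariant perforation $K$ of $G$ that does not meet the collars, let $\mu$, $\mu_-$ and $\mu_0$ be the minima of
\[
\int_G\bigl(|\nabla u|^p-\lambda r^p|u|^p\bigr),\qquad u\in\varphi+X(G\setminus K),
\]
with no constraint, with $\ell(u)\le0$ and with $\ell(u)=0$, respectively.

\begin{proposition}\label{two}
For every large $k$ and every $\lambda_0\in[\lambda_B/2,2\lambda_B]$ there is such a perforation for which
\begin{equation}\label{gap}
c\,\omega_k\le\mu_--\mu\le C\omega_k,\qquad\mu_0-\mu_-\ge c\,\omega_k
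\end{equation}
for all admissible $\varphi$ and all $\lambda\in[\lambda_0-k^{-4},\lambda_0]$.
\end{proposition}

\begin{proof}
Consider first the three corresponding minima of $J$ on $\varphi+X(G)$. Since $V\ge0$, $\ell(\varphi)=0$ and $J(\varphi)\le C$, they are attained by functions that satisfy the assumptions of Lemma \ref{ports}. Each of these functions is also a minimizer, under its own constraint, with respect to variations in $X(\W)$. We apply Proposition \ref{expansion} and \eqref{f} to each of them. The unconstrained minimizer gives the upper bound in \eqref{gap}, and the other two give the two lower bounds. So \eqref{gap} holds for $J$.

By Sobolev's inequality, it still holds, with other constants, if $V$ is replaced by an even step function as in Theorem \ref{holes} that vanishes on the collars and is close enough to $V$ in $L^{N/p}$. Let $K_i$ be the corresponding perforations. Take admissible data $\varphi_i\to\varphi$ and values $\lambda_i\to\lambda$ in the given range.

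By Theorem \ref{holes}(i), the lower limit of each of the three minima for $(K_i,\varphi_i,\lambda_i)$ is at least the corresponding minimum for the step potential. By (ii), $\mu$ and $\mu_-$ converge to these minima. Indeed, we add $\varphi_i-\varphi$ to the approximating sequences, and the constraint $\ell\le0$ is eventually satisfied because the limit minimizer has $\ell<0$. By compactness of the set of pairs $(\varphi,\lambda)$, we conclude that $K=K_i$ works for large $i$.
\end{proof}

\section{Proof of the main result}\label{proofs}

Let $B^\pm=B(\pm e_3,1)$, and let $k_0$ be large. For each $k\ge k_0$ we cover $[\lambda_B/2,2\lambda_B]$ by at most $Ck^4$ intervals as in \eqref{window}. For each interval we take $k$ copies of the set $G\setminus K$ of Proposition \ref{two}. These are the switches of \emph{generation} $k$.

To each of them we assign a center $o_i=\xi_ie_1$, with $3(k+1)^{-8}<\xi_i<3k^{-8}$, and the radius $r_i=k^{-16}$. We do so in such a way that all the balls $B(o_i,10r_i)$ are disjoint. This is possible because generation $k$ has at most $Ck^5$ switches and there is room for $ck^7$. We define
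\[
\Omega=B^+\cup B^-\cup\bigcup_i\Bigl(o_i+r_i\bigl((G_i\cup\Co_6(e_3)\cup\Co_6(-e_3))\setminus K_i\bigr)\Bigr).
\]
One has $4r_i<\dist(o_i,B^\pm)<5r_i$, and the caps $o_i+r_i\Sigma_6(\pm e_3)$ lie in $B^\pm$. So $\Omega$ is open, bounded, connected and $\tau$--invariant.

Let $B_0=B(e_3,1/4)$, and let $\ell_i(u)$ be the functional $\ell$ of the $i$th switch evaluated at $u(o_i+r_i\,\cdot)$. For a finite set $S$ of switches we define
\begin{equation}\label{F}
F_\lambda(S)=\inf\Bigl\{\int_\Omega\bigl(|\nabla u|^p-\lambda|u|^p\bigr):\ u\in X(\Omega),\ \int_{B_0}u=1,\ \ell_i(u)\le0\ \ \forall i\in S\Bigr\}.
\end{equation}

\begin{lemma}\label{apriori}
There are $\varepsilon_*,C_*>0$, depending only on $N,p$, such that the following holds if $k_0$ is large and $|\lambda-\lambda_B|\le\varepsilon_*$, whatever the perforations $K_i$ and the set $S$. The infimum in \eqref{F} is attained, and every minimizer $u$ satisfies $\|u\|_{W^{1,p}}\le C$. Moreover, for every $i$ there are $A_i\asymp r_i$ and an admissible datum $\varphi_i$ such that the restriction of $u(o_i+r_i\,\cdot)/A_i$ to $G_i$ belongs to $\varphi_i+X(G_i\setminus K_i)$.
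\end{lemma}

\begin{proof}
Let $u_B$ be the first eigenfunction of $B^+$ with $\int_{B_0}u_B=1$, extended to an odd function. It competes in \eqref{F}. Consider competitors $u$ whose energy is not larger than that of $u_B$, along a sequence with $k_0\to\infty$ and $\lambda\to\lambda_B$. The functions $u/\|u\|_p$ have Rayleigh quotient at most $\lambda_B+o(1)$, and their limits vanish outside $B^+\cup B^-$. Since $\lambda_B$ is simple and $\int_{B_0}u=1$, it follows that $u\to u_B$ in $L^p$. Hence, for $k_0$ large and $\varepsilon_*$ small, minimizers exist, are bounded in $W^{1,p}$, and are as close to $u_B$ in $L^p$ as we wish.

A minimizer $u$ solves the equation in \eqref{eq} away from $B_0$, $\tau B_0$ and the tori. By (E1) and (E3), $u\asymp1$ on $\partial B(e_3,1/2)$. By \eqref{leak},
\begin{equation}\label{leak2}
|u|\le Cr_i^{-N/p}a_i^\gamma\le r_i^2a_i^{\gamma/2}\quad\text{in }B(o_i,7a_ir_i).
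\end{equation}
Let $O$ be the part of $\Omega$ contained in $B^+\cup\bigcup_i(o_i+r_i\Co_6(e_3))$, with the closures of $B(e_3,1/2)$ and of the balls $B(o_i,6a_ir_i)$ removed. Thus $\partial O\cap\Omega$ lies on the boundaries of the removed balls. We apply (E1) to $\max\{|u|,C\}$ and to $\max\{u^-,k_0^{-1}\}$, restricted to $O$ and extended by the respective constants. It follows that $|u|\le C$ in $O$ and that $\sup_Ou^-$ is as small as we wish.

Fix $s>(N-p)/(p-1)$, so that $|x|^{-s}$ is strictly $p$--subharmonic away from the origin, and consider
\[
\Psi(x)=c\bigl(|x-e_3|^{-s}-1\bigr),\qquad\Phi(x)=C\bigl(1-|x+e_3|^{-s}\bigr).
\]
For suitable constants, and with $\sup_Ou^-$ small enough, $-\Delta_p\Psi\le-\Delta_pu\le-\Delta_p\Phi$ in $O$. Also $\Psi\le u\le\Phi$ on $\partial O$: near $o_i$ this follows from \eqref{leak2}, since $-\Psi\asymp\Phi\asymp r_i$ there. Hence $\Psi\le u\le\Phi$ in $O$.

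In particular $u\ge0$ in $O\cap B^+$, $u(o_i+\frac{11}2r_ie_3)\asymp r_i$, and $|u|\le Cr_i$ in the cone $o_i+r_i\Co_6(e_3)$. Arguing as for \eqref{neg} and using \eqref{leak2}, we find $u\ge-2r_i^2a_i^{\gamma/2}$ in this cone. The holes of the cone lie in $B(o_i,r_i/2)$, so (E2) gives $A_i:=u(o_i+r_ie_3)\asymp r_i$. We obtain $\varphi_i$ by multiplying $u(o_i+r_i\,\cdot)/A_i$, in the trunks, by a fixed radial cut--off that vanishes for $|x|\le3/4$ and equals $1$ near $|x|=1$. The bound $C_*$ is given by (E3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda_*$ be the minimum of the Rayleigh quotient on $X(\Omega)$. By the compactness argument above, for $k_0$ large we have $|\lambda_*-\lambda_B|\le\varepsilon_*/2$, and the corresponding minimizers have nonzero integral on $B_0$. Therefore
\begin{equation}\label{start}
-C(\lambda-\lambda_*)\le F_\lambda(\emptyset)\le0\qquad\text{for }\lambda_*\le\lambda\le\lambda_*+\varepsilon_*/2 .
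\end{equation}

Fix such a $\lambda$. In each generation $k$ we select $k$ switches whose interval contains $\lambda$. We number the selected switches $1,2,\dots$ by increasing generation, and from now on $S$ consists of selected switches only. If the $i$th one has generation $k$, we set $\epsilon_i=k^{-16N}\omega_k$.

A modification of $u$ inside one switch affects neither the normalization in \eqref{F} nor the other constraints. So, in the $i$th switch, a minimizer for $F_\lambda(S)$ realizes $\mu_-$ if $i\in S$ and $\mu$ if $i\notin S$, after the rescaling of Lemma \ref{apriori}. Undoing this rescaling multiplies energies by $A_i^pr_i^{N-p}\asymp r_i^N$.

Proposition \ref{two} now has two consequences. First, by modifying in the $i$th switch a minimizer for $S$ and a minimizer for $S\cup\{i\}$, we obtain
\begin{equation}\label{step}
c_1\epsilon_i\le F_\lambda(S\cup\{i\})-F_\lambda(S)\le C_1\epsilon_i\qquad\text{for }i\notin S,
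\end{equation}
with $c_1,C_1$ depending only on $N,p$. Second, since $\mu_0>\mu_-$, every minimizer $u_S$ satisfies $\ell_i(u_S)<0$ for $i\in S$. These constraints are thus inactive, and
\begin{equation}\label{approx}
-\Delta_pu_S=\lambda|u_S|^{p-2}u_S+\tfrac12F_\lambda(S)\,(\chi_{B_0}-\chi_{\tau B_0})\quad\text{in }\Omega,
\end{equation}
where the multiplier is computed by testing with $u_S$.

The ratio of the values of $\epsilon_i$ in generations $k+1$ and $k$ tends to $2^{-p}$, while generation $k+1$ contains $k+1$ selected switches. So we can fix $k_0$ such that
\begin{equation}\label{tail}
c_1\sum_{j>i}\epsilon_j>C_1\epsilon_i\qquad\text{for all }i .
\end{equation}
The number $\epsilon_1$ does not depend on $\lambda$. By \eqref{start}, there is $\lambda^*>\lambda_*$ such that $-c_1\epsilon_1<F_\lambda(\emptyset)\le0$ for all $\lambda\in[\lambda_*,\lambda^*]$.

For such a $\lambda$ let $S_0=\emptyset$. Set $S_i=S_{i-1}\cup\{i\}$ if $F_\lambda(S_{i-1}\cup\{i\})\le0$. Otherwise set $S_i=S_{i-1}$ and call $i$ \emph{rejected}. The sequence $F_\lambda(S_i)$ is nondecreasing and nonpositive, and by \eqref{step}
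\[
F_\lambda(S_i)>-C_1\epsilon_i\qquad\text{if $i$ is rejected}.
\]
The index $1$ is rejected. If there were a last rejected index, \eqref{step} and \eqref{tail} would make $F_\lambda(S_j)$ positive for large $j$, which is impossible. So infinitely many indices are rejected, and $F_\lambda(S_i)\to0$.

The functions $u_{S_i}$ are bounded in $W^{1,p}_0(\Omega)$, so a subsequence converges weakly, and strongly in $L^p$, to some $u$ with $\int_{B_0}u=1$. Testing \eqref{approx} with $u_{S_i}-u$ and using \eqref{Dlow}, we see that the convergence is strong in $W^{1,p}_0(\Omega)$. Hence $u$ is a nontrivial solution of \eqref{eq}, and (i) is proved.

For (ii), let $t=(\lambda_*/\lambda^*)^{1/p}<1$. The diameters of the sets $t^n\Omega$, $n\ge0$, are summable, so disjoint translates of these sets fit in a bounded region. Let $\Omega'$ be their union. An eigenfunction of one component, extended by zero, is an eigenfunction of $\Omega'$. Therefore
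\[
\sigma_p(\Omega')\supset\bigcup_{n\ge0}t^{-np}[\lambda_*,\lambda^*]=[\lambda_*,+\infty).\qedhere
\]
\end{proof}

We close with some comments on the hypotheses. The condition $p<2$ produces the two wells in \eqref{f} and the small factor $(\eta/\vartheta)^{(2-p)/2}$ in Proposition \ref{expansion}. The condition $N\ge3$ lets each trunk reach every second spoke without crossings, and it gives $\tau$ a line of fixed points on which to center the switches. No further relation between $p$ and $N$ is needed, because the accuracy $\delta$ is obtained by shrinking the ports, which takes no room. The argument does not cover planar or smooth domains, and it does not give a half--line of eigenvalues on a connected set.

\end{document}
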